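\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{A short proof of the exponent $7/6$\\ in Heilbronn's triangle problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short, self-contained proof that any $n$ points in the unit square contain three that span a triangle of area $O(n^{-7/6}(\log n)^{2/3})$. This implies the bound $n^{-8/7-1/2000}$ of Cohen, Pohoata and Zakharov, and sharpens their later bound $n^{-7/6+o(1)}$. The proof estimates one integral in two ways. It uses an explicit positive definite function and one application of Cauchy's theorem.
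\end{abstract}

\section{Introduction}

Let $\Delta(n)$ be the least number such that any $n$ points in $[0,1]^2$ contain three that span a (possibly degenerate) triangle of area at most $\Delta(n)$. We write $X\lesssim Y$ if $X\le CY$ for an absolute constant $C$.

\paragraph{Previous results.}
The trivial bound $\Delta(n)\lesssim 1/n$ was improved by Roth \cite{Roth51} and by Schmidt \cite{Schmidt}. Roth \cite{Roth72} obtained the first power saving, and Koml\'os, Pintz and Szemer\'edi \cite{KPS} refined his method to get $n^{-8/7+o(1)}$. Cohen, Pohoata and Zakharov \cite{CPZ1} proved that
\begin{equation}\label{eq:target}
\Delta(n)\le n^{-8/7-1/2000}\qquad\text{for all sufficiently large } n.
\end{equation}
In a second paper \cite{CPZ2} they proved $\Delta(n)\le n^{-7/6+o(1)}$. To our knowledge this is the best bound previously known.

Both proofs follow Roth's two-step strategy: find many point--line incidences at a coarse scale, then carry them to a fine scale with a high--low inequality. The proof in \cite{CPZ1} relies on the radial projection theorem of Orponen, Shmerkin and Wang \cite{OSW}, and through it on discretized sum-product theory. The proof in \cite{CPZ2} rescales to a configuration satisfying a Frostman condition on rectangles of all shapes, passes to a uniform subset, and analyses its two-parameter branching function. Cohen's lecture notes \cite{Cohen} give an exposition, again based on rescaling, Frostman conditions and the two-step strategy.

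\paragraph{What is new.}
We prove the following two theorems directly.

\begin{theorem}\label{thm:H}
For all $n\ge3$ we have $\Delta(n)\lesssim n^{-7/6}(\log n)^{2/3}$.
\end{theorem}

Since $\frac76=\frac87+\frac1{42}$, Theorem~\ref{thm:H} implies \eqref{eq:target}.

\begin{theorem}\label{thm:PL}
Let $N\ge2$, let $p_1,\dots,p_N\in[0,1]^2$, and let $L_j$ be a line through $p_j$ for each $j$. Then
\[
\min_{j\ne k}\dist(p_j,L_k)\lesssim\Bigl(\frac{\log N}{N}\Bigr)^{2/3}.
\]
\end{theorem}

Theorem~\ref{thm:PL} with the bound $N^{-2/3+o(1)}$ is \cite[Corollary 1.2]{CPZ2}, and Pohoata \cite{Poh} has shown that the exponent $2/3$ is sharp. The short deduction of Theorem~\ref{thm:H} from Theorem~\ref{thm:PL} is also from \cite{CPZ2}; we repeat it in Section~\ref{sec:H}.

Our contribution is the proof of Theorem~\ref{thm:PL}, which also replaces the $N^{o(1)}$ loss by a power of a logarithm. It uses no projection theory, high--low inequality, regular subsets or induction on scales, and it depends on none of the cited papers. We do not reprove the more general incidence theorems of \cite{CPZ2}.

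\paragraph{The idea and its sources.}
Give the line through $p_j=(x_j,y_j)$ the weight $|x-x_j|^{-1/2}$. Let two weighted lines interact through a positive definite function of their vertical distance, at scale $\delta$. For the right function, the interaction is \emph{nonpositive} whenever each line stays $\delta$ away from the other's marked point. So the total energy of $m$ such lines is essentially at most the sum of their self-energies, which is $O(m\log m)$ after a truncation. On the other hand, the low frequencies alone contribute $\gtrsim m^2\delta^{3/2}$.

Playing positive definiteness against an off-diagonal sign condition is Delsarte's method \cite{Del}. Quadratic estimates for functions attached to lines were brought to this problem by Roth \cite{Roth72}. Our choice of exponents was suggested by the operator inequality $|p|^a|q|^b+|q|^b|p|^a\ge0$ for momentum and position, due to Chen and Siedentop \cite{CS} after work of Lieb, in the one-dimensional borderline case $a=b=\frac12$. That inequality is not used below.

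\section{The kernel}

For $t\in\R$ let
\[
K(t)=\sqrt{|t+1|}+\sqrt{|t-1|}-2\sqrt{|t|}.
\]
This function is even and continuous, and $K(0)=2$. As a second difference of $\sqrt{|t|}$, it is $O(|t|^{-3/2})$ at infinity, so it is bounded and integrable. By concavity of the square root, $K(t)\le0$ for $|t|\ge1$.

It is classical that $K$ is positive definite. Indeed, by scaling,
\[
\int_0^\infty\frac{1-\cos(\xi t)}{\xi^{3/2}}\,d\xi=\kappa\sqrt{|t|}
\]
for a constant $0<\kappa<\infty$. Since $\cos(\xi(t+1))+\cos(\xi(t-1))=2\cos(\xi t)\cos\xi$, this gives
\begin{equation}\label{eq:fourier}
K(t)=\frac2\kappa\int_0^\infty\cos(\xi t)\,\frac{1-\cos\xi}{\xi^{3/2}}\,d\xi .
\end{equation}

The key property of $K$ is the following.

\begin{lemma}\label{lem:sign}
If $a\ne b$ are real numbers with $|a|,|b|\ge1$, then
\[
J:=\int_\R\frac{K(t)}{\sqrt{|t-a|\,|t-b|}}\,dt\le0 .
\]
\end{lemma}

\begin{proof}
Since $K$ is even and $J$ is symmetric in $a$ and $b$, we may assume that $a<b$ and $a\le-1$. Let $\sqrt z$ be the continuous branch of the square root on the closed upper half-plane with $\sqrt1=1$, so that $\sqrt t=i\sqrt{|t|}$ for $t<0$. Put
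\[
h(z)=\sqrt{z+1}+\sqrt{z-1}-2\sqrt z,\qquad f(z)=\frac{h(z)}{\sqrt{z-a}\,\sqrt{z-b}} .
\]
The function $f$ is holomorphic in the open upper half-plane. It is continuous up to the real axis except at $a$ and $b$, where it is $O(|z-a|^{-1/2})$ and $O(|z-b|^{-1/2})$ respectively. At infinity $h(z)=O(|z|^{-3/2})$, so $f(z)=O(|z|^{-5/2})$. Apply Cauchy's theorem to a large half-disc with small half-discs around $a$ and $b$ removed. The integrals over the three arcs tend to zero, so $\int_\R f(t)\,dt=0$.

Let $I_1,I_2,I_3$ be the integrals of $h(t)/\sqrt{|t-a|\,|t-b|}$ over $(-\infty,a)$, $(a,b)$ and $(b,\infty)$. On these intervals $\sqrt{t-a}\,\sqrt{t-b}$ equals $\sqrt{|t-a|\,|t-b|}$ times $-1$, $i$ and $1$ respectively. Hence
\begin{equation}\label{eq:cauchy}
-I_1-iI_2+I_3=0 .
\end{equation}
Write $S(z)=\Re z+\Im z$. For real $t$ we have $S(\sqrt t)=\sqrt{|t|}$, so $K(t)=S(h(t))$ and
\[
J=S(I_1)+S(I_2)+S(I_3).
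\]
Moreover, $h=iK$ on $(-\infty,-1]$ and $h=K$ on $[1,\infty)$. In particular $I_1=i\alpha$ with $\alpha$ real and $\alpha\le0$. There are two cases.
\begin{itemize}
\item If $b\ge1$, then $I_3=\gamma$ is real, and \eqref{eq:cauchy} gives $I_2=-\alpha-i\gamma$. So $J=\alpha+(-\alpha-\gamma)+\gamma=0$.
\item If $b\le-1$, then $I_2=i\beta$ with $\beta$ real, and \eqref{eq:cauchy} gives $I_3=-\beta+i\alpha$. So $J=\alpha+\beta+(\alpha-\beta)=2\alpha\le0$.\qedhere
\end{itemize}
\end{proof}

\section{Proof of Theorem~\ref{thm:PL}}

Let $2\delta=\min_{j\ne k}\dist(p_j,L_k)$. Then $2\delta\le\sqrt2$, so $\delta\le1$ and we may assume $N\ge3$. After exchanging the coordinates if necessary, at least $m=\lceil N/2\rceil\ge2$ of the lines have slope in $[-1,1]$. We keep $m$ such lines and number them $1,\dots,m$. It suffices to prove
\begin{equation}\label{eq:goal}
m\,\delta^{3/2}\lesssim\log m .
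\end{equation}
This is clear if $\delta<4/m$, so assume $\delta\ge4/m$.

\paragraph{Setup.}
Let $x_j$ be the first coordinate of $p_j$, and write $L_j$ as the graph of $\ell_j(x)=c_jx+d_j$. Then
\begin{equation}\label{eq:range}
0\le x_j\le1,\qquad|c_j|\le1,\qquad|d_j|\le2 .
\end{equation}
Vertical distance is at least Euclidean distance, so $|\ell_j(x_j)-\ell_k(x_j)|\ge2\delta$ for $j\ne k$.

Keeping $d_j$ fixed and preserving \eqref{eq:range}, move each $x_j$ and each $c_j$ by at most $1/m$ so that $m^2x_j$ and $m^2c_j$ become integers congruent to $j$ modulo $m$. The quantity
\[
\ell_j(x_j)-\ell_k(x_j)=(c_j-c_k)x_j+d_j-d_k
\]
changes by at most $4/m\le\delta$. So, in the same notation, for all $j\ne k$ we now have
\begin{equation}\label{eq:sep}
|\ell_j(x_j)-\ell_k(x_j)|\ge\delta,\qquad|x_j-x_k|\ge m^{-2},\qquad|c_j-c_k|\ge m^{-2}.
\end{equation}
Define
\[
F_{jk}(x)=\frac{K\bigl((\ell_j(x)-\ell_k(x))/\delta\bigr)}{\sqrt{|x-x_j|\,|x-x_k|}},
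\qquad
U=\bigcup_{r=1}^m\bigl(x_r-m^{-5},\,x_r+m^{-5}\bigr),
\]
and let $\Omega=[-m^3,m^3]\setminus U$. We estimate the energy
\[
E=\int_\Omega\,\sum_{j,k=1}^mF_{jk}(x)\,dx
\]
from below and from above.

\paragraph{Lower bound.}
By \eqref{eq:fourier}, for every $x\in\Omega$,
\[
\sum_{j,k=1}^mF_{jk}(x)=\frac2\kappa\int_0^\infty\Biggl|\sum_{j=1}^m\frac{e^{i\xi\ell_j(x)/\delta}}{\sqrt{|x-x_j|}}\Biggr|^2\,\frac{1-\cos\xi}{\xi^{3/2}}\,d\xi .
\]
The integrand is nonnegative, so for a lower bound on $E$ we may restrict to $x\in[2,3]\subset\Omega$ and $0<\xi\le\delta/5$. In this range \eqref{eq:range} gives $|\xi\ell_j(x)/\delta|\le1$ and $|x-x_j|\le3$. The inner sum therefore has real part at least $m\cos(1)/\sqrt3$. Also $1-\cos\xi\gtrsim\xi^2$. Hence
\begin{equation}\label{eq:lower}
E\gtrsim m^2\int_0^{\delta/5}\xi^{1/2}\,d\xi\gtrsim m^2\delta^{3/2}.
\end{equation}

\paragraph{Upper bound.}
On $\Omega$ we have $m^{-5}\le|x-x_j|\le2m^3$, so each diagonal term satisfies
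\[
\int_\Omega F_{jj}=\int_\Omega\frac{2\,dx}{|x-x_j|}\le4\log(2m^8)\lesssim\log m .
\]

Now let $j\ne k$. By \eqref{eq:sep}, applied to both $(j,k)$ and $(k,j)$, the affine map $t=(\ell_j(x)-\ell_k(x))/\delta$ is invertible and sends $x_j,x_k$ to distinct numbers $a,b$ with $|a|,|b|\ge1$. Under this substitution the Jacobian cancels the scaling of the denominator of $F_{jk}$. So Lemma~\ref{lem:sign} gives
\[
\int_\R F_{jk}(x)\,dx=\int_\R\frac{K(t)}{\sqrt{|t-a|\,|t-b|}}\,dt\le0 ,
\]
and consequently
\[
\int_\Omega F_{jk}\le\int_{|x|>m^3}|F_{jk}|+\int_U|F_{jk}| .
\]

Both terms on the right are $O(1/m)$. For $|x|>m^3$ the denominator of $F_{jk}$ is at least $m^3/2$, so
\[
\int_{|x|>m^3}|F_{jk}|\le\frac2{m^3}\cdot\frac{\delta}{|c_j-c_k|}\int_\R|K(t)|\,dt\lesssim\frac1m .
\]
The set $U$ has measure at most $2m^{-4}$. For any $y\in\R$, splitting at $|x-y|=m^{-4}$ gives
\[
\int_U|x-y|^{-1/2}\,dx\le4m^{-2}+m^2\cdot2m^{-4}=6m^{-2}.
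\]
For every $x$, one of $|x-x_j|$ and $|x-x_k|$ is at least $m^{-2}/2$. As $K$ is bounded,
\[
\int_U|F_{jk}|\lesssim m\int_U\bigl(|x-x_j|^{-1/2}+|x-x_k|^{-1/2}\bigr)\,dx\lesssim\frac1m .
\]

Summing over all $j$ and $k$, we obtain
\[
E\lesssim m\log m+m^2\cdot\frac1m\lesssim m\log m .
\]
Together with \eqref{eq:lower}, this proves \eqref{eq:goal}.\qed

\section{Proof of Theorem~\ref{thm:H}}\label{sec:H}

We may assume $n\ge8$. Partition $[0,1]^2$ into $s^2$ square cells of side $1/s$, where $s=\lfloor\sqrt{n/2}\rfloor$. In each cell, pair up the given points, leaving at most one unpaired. At most $s^2\le n/2$ points are left over. So we get $N$ disjoint pairs $\{p_j,q_j\}$, where $n/4\le N\le n/2$, and each satisfies $|p_j-q_j|\le\sqrt2/s\lesssim n^{-1/2}$.

Let $L_j$ be the line through $p_j$ and $q_j$. By Theorem~\ref{thm:PL} there are $j\ne k$ with $\dist(p_j,L_k)\lesssim n^{-2/3}(\log n)^{2/3}$. The three distinct points $p_j,p_k,q_k$ span a triangle of area
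\[
\tfrac12\,|p_k-q_k|\,\dist(p_j,L_k)\lesssim n^{-7/6}(\log n)^{2/3}.
\]
This proves Theorem~\ref{thm:H}, and with it \eqref{eq:target}.\qed

\begin{thebibliography}{99}

\bibitem{CS}
L.~Chen and H.~Siedentop, \emph{Positivity of $|p|^a|q|^b+|q|^b|p|^a$}, J. Funct. Anal. 264 (2013), 2817--2824.

\bibitem{Cohen}
A.~Cohen, \emph{Incidence lower bounds minicourse}, lecture notes, Budapest, June 2026. \url{https://cims.nyu.edu/~ac6074/IncLowerBdsSummerSchool.pdf}

\bibitem{CPZ1}
A.~Cohen, C.~Pohoata and D.~Zakharov, \emph{A new upper bound for the Heilbronn triangle problem}, arXiv:2305.18253 (2023).

\bibitem{CPZ2}
A.~Cohen, C.~Pohoata and D.~Zakharov, \emph{Lower bounds for incidences}, Invent. Math. 240 (2025), 1045--1118; arXiv:2409.07658.

\bibitem{Del}
P.~Delsarte, \emph{An algebraic approach to the association schemes of coding theory}, Philips Res. Rep. Suppl. 10 (1973).

\bibitem{KPS}
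J.~Koml\'os, J.~Pintz and E.~Szemer\'edi, \emph{On Heilbronn's triangle problem}, J. London Math. Soc. (2) 24 (1981), 385--396.

\bibitem{OSW}
T.~Orponen, P.~Shmerkin and H.~Wang, \emph{Kaufman and Falconer estimates for radial projections and a continuum version of Beck's theorem}, Geom. Funct. Anal. 34 (2024), 164--201.

\bibitem{Poh}
C.~Pohoata, \emph{The sharp exponent for the minimal distance problem}, arXiv:2607.20422 (2026).

\bibitem{Roth51}
K.~F.~Roth, \emph{On a problem of Heilbronn}, J. London Math. Soc. 26 (1951), 198--204.

\bibitem{Roth72}
K.~F.~Roth, \emph{On a problem of Heilbronn, II} and \emph{III}, Proc. London Math. Soc. (3) 25 (1972), 193--212 and 543--549.

\bibitem{Schmidt}
W.~M.~Schmidt, \emph{On a problem of Heilbronn}, J. London Math. Soc. (2) 4 (1972), 545--550.

\end{thebibliography}

\end{document}
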